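# The steady compressible Euler limit of the Boltzmann equation with evaporation and condensation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary hard-sphere Boltzmann equation in a three-dimensional slab as the Knudsen number tends to zero, while the Mach number and the incoming data stay fixed. For data near those of a uniform subsonic stream crossing the slab, we construct nonnegative solutions with bounds independent of the Knudsen number. We prove that they converge, with a rate and up to the walls, to a steady compressible Euler flow corrected by two nonlinear Knudsen layers. The limit satisfies the boundary conditions predicted by Aoki and Sone. We apply the result to a vapour between two condensed phases at rest with nonuniform temperatures.

**Contents.** 1. Introduction. 2. Main result and outline of the proof. 3. Some auxiliary results. 4. The linearized operator. 5. The nonlinear problem. 6. Application to walls at rest.

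## 1. Introduction

A vapour that evaporates from one surface and condenses on another is out of local equilibrium near those surfaces, however small its mean free path is. Its steady states are described by the Boltzmann equation. In the slab $\Omega=\mathbb T^2\times(0,1)$, with $x=(x',x_3)$ and $v=(v',v_3)$, the problem reads

$$\epsilon\, v\cdot\nabla F=Q(F,F)\quad\text{in }\Omega\times\mathbb R^3,\qquad F=h\quad\text{on }\Sigma. \tag{1.1}$$

Here $\epsilon$ is the Knudsen number, and $\Sigma=\{x_3=0,\ v_3>0\}\cup\{x_3=1,\ v_3<0\}$ is the incoming set. Since $v$ determines the wall, $h$ is a function of $(x',v)$. The hard-sphere operator is the symmetric bilinear map $Q=Q^+-Q^-$ given by

$$Q^+(f,f)=\iint|(v-v_*)\cdot\omega|\,f(\tilde v)f(\tilde v_*)\,d\omega\,dv_*,\qquad Q^-(f,f)=f\,\nu[f],$$

where $\nu[f]=\iint|(v-v_*)\cdot\omega|f(v_*)\,d\omega\,dv_*$ and $\tilde v,\tilde v_*$ are the velocities after collision. For $U=(\rho,u,T)$ we write $M_U=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$.

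The formal limit $\epsilon\to0$ at finite Mach number was described by Aoki and Sone [1], see also [26]. In the bulk, $F$ should approach $M_U$, where $U$ solves the steady Euler system

$$\operatorname{div}(\rho u)=0,\qquad \operatorname{div}(\rho u\otimes u)+\nabla(\rho T)=0,\qquad \operatorname{div}\big(\rho u(|u|^2+5T)\big)=0. \tag{1.2}$$

The boundary conditions for (1.2) are implicit. Put $U^-=U(x',0)$ and $U^+=U(x',1)$. For each $x'$ there must be Knudsen layers $H^\pm(x',y,v)$, $y>0$, such that

$$\begin{cases}\mp v_3\,\partial_yH^\pm=2Q(M_{U^\pm},H^\pm)+Q(H^\pm,H^\pm),\\ M_{U^\pm}+H^\pm=h\quad\text{for }y=0,\ \mp v_3>0,\\ H^\pm\to0\quad\text{as }y\to\infty.\end{cases} \tag{1.3}$$

In the subsonic range this amounts to four conditions where the gas enters and one where it leaves. Problem (1.3) has a large literature. We refer to [3, 9] for the linear theory, to [5, 19, 21, 27] for nonlinear layers, to [25] for multidimensional layers with a constant far field, and to the survey [4].

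The compressible Euler limit is well developed for the time-dependent equation. Smooth flows are treated in [6, 17, 23], impermeable walls in [16, 18], and discontinuous flows in [8, 28]. The stationary results concern other regimes. The paper [13] derives a one-dimensional viscous flow. In [11, 24] the data are $O(\epsilon)$ perturbations of a Maxwellian, and in [12] the temperature varies by order one but the velocity is $O(\epsilon)$. To our knowledge, the passage from (1.1) to (1.2)–(1.3), which is the stationary inviscid case of Hilbert's problem of hydrodynamic limits, has remained open for subsonic flows in several dimensions. In this article we prove it near uniform streams.

### 1.1. Main ideas and techniques

There are two difficulties. The Knudsen layers are as large as the perturbation of the data, so they are not small in $\epsilon$. Moreover, the subsonic system (1.2) is partly hyperbolic and partly elliptic, so the entropy flux has no sign and no variable can play the role of time.

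We do not use a Hilbert expansion. We write $F$ as a local Maxwellian plus a remainder, as in [20], but we choose the Maxwellian that has the same *normal fluxes* as $F$. The conservation laws then make its parameters Lipschitz uniformly in $\epsilon$, even inside the layers. The layers lie entirely in the remainder, on which the collision operator is coercive. In the linearized problem, the entropy flux through each plane $x_3=\text{const}$ controls the fluid variables up to the pressure. The pressure solves an elliptic equation, whose boundary values are controlled by the entropy flux through the walls.

We also use the $L^2$–$L^\infty$ method of [15, 17], elliptic test functions as in [10], and uniform tangential estimates in the spirit of [22]. An expansion-free approach to the time-dependent incompressible limit appears in [2]. The simplest form of our result is the following.

**Theorem 1.1.** *Let $U_0=(1,u_0,1)$ with $u_{0,3}>0$ and $|u_0|^2<5/3$. There are $\eta_0,\epsilon_0,C>0$ with the following property. If $h\ge0$ and*
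$$\sup_v e^{3|v|^2/8}\|h(\cdot,v)-M_{U_0}(v)\|_{H^3(\mathbb T^2)}\le\eta_0,$$
*then (1.2)–(1.3) has a solution $(U,H^\pm)$, and for every $\epsilon\le\epsilon_0$ problem (1.1) has a solution $F^\epsilon\ge0$ with*
$$\Big|F^\epsilon-M_U-H^-\Big(x',\frac{x_3}\epsilon,v\Big)-H^+\Big(x',\frac{1-x_3}\epsilon,v\Big)\Big|\le C\epsilon^{1/3}e^{-3|v|^2/8}. \tag{1.4}$$

**Remark 1.2.** Both solutions are locally unique, see Theorem 2.2. Hence every steady Euler flow $U$ close to $U_0$ in $W^{1,\infty}$, with traces close in $H^3$, is a hydrodynamic limit: take $h=M_U$ and $H^\pm=0$. This includes rotational flows, such as $u=(0,0,w(x'))$, $\rho=\rho(x')$, $T=1/\rho$.

In the physical problem the walls are at rest and emit centred Maxwellians. Such data are not covered by Theorem 1.1, since their distance to $M_{U_0}$ is comparable to $u_{0,3}$. They are covered by the next result.

**Theorem 1.3.** *For every sufficiently small $m>0$ there are constants $(\rho_m^\pm,T_m^\pm)=(1,1)+O(m)$ and $\eta_m>0$ with the following property. Let the walls $x_3=0$ and $x_3=1$ emit $M_{(\rho_w^-,0,T_w^-)}$ and $M_{(\rho_w^+,0,T_w^+)}$, where*
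$$\|(\rho_w^\pm,T_w^\pm)-(\rho_m^\pm,T_m^\pm)\|_{H^3(\mathbb T^2)}\le\eta_m .$$
*Then the conclusion of Theorem 1.1 holds, with constants depending on $m$ and with $U$ close to $(1,me_3,1)$.*

**Remark 1.4.** The results are perturbative, although the admissible size of the data does not depend on $\epsilon$. We do not treat curved walls or layers of large amplitude, and we do not claim that the rates are optimal.

### 1.2. General assumptions

We fix an integer $s\ge3$, and we put $\mu=e^{-3|v|^2/8}$ and $\langle v\rangle=1+|v|$. For $p\in\{2,\infty\}$ let

$$\|f\|_{p,k}=\operatorname*{ess\,sup}_v\ \mu^{-1}\|f(\cdot,v)\|_{L^p(0,1;H^k(\mathbb T^2))},\qquad \|f\|'_{p,k}=\|f/\langle v\rangle\|_{p,k}.$$

For functions of $y>0$ we use the same notation with $L^p(0,\infty)$. On $\Sigma$ we use $|h|_k=\operatorname{ess\,sup}_v\mu^{-1}\|h(\cdot,v)\|_{H^k}$.

Solutions are taken in the Banach space $\mathcal Y_k$ with norm $\|f\|_{\infty,k}+\|v\cdot\nabla f\|'_{\infty,k}$. For a.e. $v$, its elements are continuous in $x_3$ with values in $H^k$. We write $|f|_k$ for the norm of the trace of $f$ on $\Sigma$.

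Let $\Psi=(1,v,|v|^2/2)$. We call $f$ *microscopic* if $\int\Psi f\,dv=0$, and *flux-free* if $\int v_3\Psi f\,dv=0$. Every $Q(f,g)$ is microscopic. Hence the solutions of (1.3) are flux-free. System (1.2) says that $v\cdot\nabla M_U$ is microscopic.

Our reference state consists of the following objects.

- **(A1)** A stream $U_0=(1,u_0,1)$ with $u_{0,3}>0$ and $|u_0|^2<5/3$. We put $M_0=M_{U_0}$.
- **(A2)** Two solutions $H_0^\pm(y,v)$ of the first equation in (1.3) with $U^\pm=U_0$, such that $|H_0^\pm|\le\kappa\mu e^{-\sigma y}$. The choice $H_0^\pm=0$ is allowed.

The reference data are $h_0=M_0+H_0^\pm(0,v)$ for $\mp v_3>0$.

The constants $C_0,c_0$ depend at most on $\sigma$. The constants $C,c$ may also depend on $u_0$ and $s$. Only $C_\epsilon$ depends on $\epsilon\in(0,1]$. The distinction between $C_0$ and $C$ is needed for Theorem 1.3, where $\kappa$ is comparable to $u_{0,3}$.

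### 1.3. Plan of the paper

Section 2 states the general theorem and reduces it to three claims. Section 3 collects auxiliary estimates. Section 4 contains the uniform linear estimate and proves the first claim. The other two are proved in Section 5. Theorem 1.3 is proved in Section 6.

## 2. Main result and outline of the proof

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. For a pair $H=(H^-,H^+)$ put

$$H_\epsilon=\chi(x_3)H^-(x',x_3/\epsilon,v)+\chi(1-x_3)H^+(x',(1-x_3)/\epsilon,v).$$

Let $G_0=(H_0)_\epsilon$, $F_0=M_0+G_0$ and $d=\min(x_3,1-x_3)$. Then $G_0$ is flux-free and independent of $x'$, and

$$|G_0|\le\kappa\mu\,e^{-\sigma d/\epsilon}. \tag{2.1}$$

**Definition 2.1.** A function $F$ is *$\delta$-small* if $F=M_U+G_0+G$, where $G$ is flux-free and
$$\|U-U_0\|_{W^{1,\infty}}+\|G\|_{\infty,2}+\epsilon^{-1/2}\|G\|_{2,2}\le\delta .$$
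A solution $(U,H^\pm)$ of (1.2)–(1.3) is *$\delta$-small* if $|H^\pm|/\mu$ decays exponentially in $y$, uniformly in $(x',v)$, and
$$\|U-U_0\|_{W^{1,\infty}}+\sum_\pm\big(\|H^\pm-H_0^\pm\|_{\infty,2}+\|H^\pm-H_0^\pm\|_{2,2}\big)\le\delta .$$

**Theorem 2.2.** *For every $\sigma>0$ there is $\kappa_0=\kappa_0(\sigma)>0$ with the following property. Assume (A1) and (A2) with $\kappa\le\kappa_0$. Then there are $\delta,\eta_0,\epsilon_0,C>0$ such that, if $h\ge0$, $\eta:=|h-h_0|_s\le\eta_0$ and $\epsilon\le\epsilon_0$, the following statements hold.*

*(i) Problem (1.1) has exactly one $\delta$-small solution $F^\epsilon=M_{U^\epsilon}+G_0+G^\epsilon$. It is nonnegative, and*
$$\|F^\epsilon-F_0\|_{\infty,s}+\|U^\epsilon-U_0\|_{W^{1,\infty}}+\|G^\epsilon\|_{\infty,s}+\epsilon^{-1/2}\|G^\epsilon\|_{2,s-1}\le C(\eta+\epsilon). \tag{2.2}$$

*(ii) Problem (1.2)–(1.3) has exactly one $\delta$-small solution $(U,H^\pm)$.*

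*(iii) We have $\|F^\epsilon-M_U-H_\epsilon\|_{\infty,0}\le C\epsilon^{1/2}$, and (1.4) holds.*

Theorem 1.1 is the case $H_0^\pm=0$, $s=3$.

*Proof.* We choose first $\kappa_0$, then $\delta$, and finally $\eta_0$ and $\epsilon_0$. We measure source terms by

$$\mathcal S(S_1,S_2)=\|S_1\|'_{\infty,0}+\epsilon^{-1/2}\|S_1\|'_{2,0}+\epsilon\|S_2\|'_{\infty,0}+\|S_2\|'_{2,0}.$$

The proof rests on three claims, which are established in Sections 4.2, 5.2 and 5.3.

**Claim 1.** *Let $F,\bar F\in\mathcal Y_0$ be $\delta$-small and equal on $\Sigma$. Suppose that $F$ solves the equation in (1.1), and that $\epsilon v\cdot\nabla\bar F-Q(\bar F,\bar F)=S_1+\epsilon S_2$ with $S_1$ microscopic. Then $\|F-\bar F\|_{\infty,0}\le C\mathcal S(S_1,S_2)$.*

**Claim 2.** *Problem (1.1) has a nonnegative solution satisfying (2.2), with $G^\epsilon$ flux-free.*

**Claim 3.** *Problem (1.2)–(1.3) has a solution with $|H^\pm|\le C\mu e^{-cy}$ and*
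$$\|U-U_0\|_{W^{1,\infty}\cap L^\infty H^s}+\|H^\pm-H_0^\pm\|_{\infty,s}+\|H^\pm-H_0^\pm\|_{2,s-1}\le C\eta .$$

Claims 1 and 2 give (i). Now let $(U,H^\pm)$ be any $\delta$-small solution of (1.2)–(1.3). Then $\bar F=M_U+H_\epsilon$ is $\delta$-small and equals $h$ on $\Sigma$. Its residual is $S_1+\epsilon S_2$, where $S_1=\epsilon v\cdot\nabla M_U$ is microscopic by (1.2). For $x_3\le1/2$,

$$S_2=\chi\,v'\cdot\nabla_{x'}H^-+\chi'v_3H^--\frac{2\chi}\epsilon Q(M_U-M_{U^-},H^-)+\frac{\chi-\chi^2}\epsilon Q(H^-,H^-),$$

and the formula near the other wall is symmetric. We have $|U-U^-|\le Cx_3=C\epsilon y$, and $H^-$ decays exponentially. The product estimate (3.3) therefore gives $\|S_2\|'_{\infty,0}\le C$ and $\|S_2\|'_{2,0}\le C\epsilon^{1/2}$. Claim 1 yields

$$\|F^\epsilon-M_U-H_\epsilon\|_{\infty,0}\le C\epsilon^{1/2},$$

where $C$ depends on the decay of $H^\pm$.

Since $F^\epsilon$ does not depend on the chosen limit solution, taking normal fluxes shows that $U$ is unique, and then so are $H^\pm$. Together with Claim 3 this proves (ii) and the first part of (iii). The same difference is bounded in $\|\cdot\|_{\infty,3}$, so (1.4) follows from $\|f\|_{L^\infty(\mathbb T^2)}\le C\|f\|_{L^2}^{2/3}\|f\|_{H^3}^{1/3}$. Removing the cutoffs produces an exponentially small error. ∎

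## 3. Some auxiliary results

Except for Lemma 3.1, this section does not use the condition $u_{0,3}>0$. In particular, it applies to $u_0=0$.

### 3.1. The collision operator

Let $|U-U_0|\le1/10$. Then $M_U$ and its derivatives with respect to $U$ are $O(\mu)$. We write

$$(f,g)=\int\frac{fg}{M_U}\,dv,\qquad [f]^2=(\langle v\rangle f,f),\qquad [f]'=[f/\langle v\rangle].$$

For functions of $x$, the quantities $(f,g)$ and $[f]^2$ are also integrated over $x'$, so they are functions of $x_3$. Since $\mu^2/M_U$ has Gaussian decay,

$$\|[f]\|_{L^p(0,1)}\le C_0\|f\|_{p,0}, \tag{3.1}$$

and this remains true with any fixed power of $\langle v\rangle$ inserted on the left.

The operator $L_U=-2Q(M_U,\cdot)$ is symmetric. Its kernel $\mathcal N_U$ is spanned by the components of $\Psi M_U$, and it is the range of $DM_U$, the derivative with respect to $U$. Let $P$ be the orthogonal projection onto $\mathcal N_U$, and let $f^\perp=f-Pf$. Pointwise in $x$ we have the classical bounds [7, Chapter 7], [14]

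$$c_0[f^\perp]^2\le(L_Uf,f)\le C_0[f^\perp]^2,\qquad [Q(f,g)]'\le C_0[f][g]. \tag{3.2}$$

Conservation of energy gives $Q^+(\mu,\mu)=Q^-(\mu,\mu)\le C_0\langle v\rangle\mu$. By Minkowski's inequality,

$$\|Q(f,g)\|'_{p,k}\le C\|f\|_{p,k_1}\|g\|_{\infty,k_2}\qquad\text{if }H^{k_1}\cdot H^{k_2}\subset H^k. \tag{3.3}$$

We use this for $k=0$ and $k_1+k_2\ge2$, and for $k=k_1=k_2\ge2$. In the same way, if $|g|\le A\mu$, then $\|Q(f,g)\|'_{p,k}\le C_0A\|f\|_{p,k}$, provided that $k=0$ or that $g$ is independent of $x'$.

Write $L_0:=L_{U_0}=\nu-K$, where $\nu=\nu[M_0]$ is comparable to $\langle v\rangle$. Then $|Kf|\le K^+|f|$, where $K^+f=2Q^+(M_0,f)+M_0\,\nu[f]$. By Grad's estimates with a Gaussian weight [15, Lemma 3], the kernel $k^+$ of $K^+$ satisfies

$$k^+(v,v_*)\frac{\mu(v_*)}{\mu(v)}\le C_0\frac{e^{-c_0|v-v_*|^2}}{|v-v_*|},\qquad K^+\mu\le C_0\frac{\mu}{\langle v\rangle}. \tag{3.4}$$

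The drift $u_0$ only adds a factor $e^{|v-v_*|}$ to the usual estimate, and the Gaussian absorbs it.

We use the second bound in (3.4) for large $v$. For bounded $v$ we use the first one to discard those $v_*$ that are large, close to $v$, or close to the plane $v_{*3}=0$. It follows that for every $\gamma>0$ there is a compact set $V_\gamma\subset\{v_3\ne0\}$ such that, for all $r\ge0$,

$$K^+r\le\mu\Big(\gamma\sup\frac r\mu+C_\gamma\int_{V_\gamma}r\,dv\Big). \tag{3.5}$$

Finally, write
$$Pf=M_U\Big(\varrho+\frac{b\cdot(v-u)}T+\frac\vartheta2\Big(\frac{|v-u|^2}T-3\Big)\Big),\qquad \varpi=\varrho+\vartheta .$$
Thus $b$ is the perturbation of the velocity, and $\varpi$ is the relative perturbation of the pressure. A Gaussian integration gives, pointwise in $x$,

$$(v_3Pf,Pf)=u_3(Pf,Pf)+2\rho\,b_3\varpi. \tag{3.6}$$

**Lemma 3.1.** *The map $\mathcal F(U)=\int v_3\Psi M_U\,dv$ is a diffeomorphism near $U_0$. If $U$ is near $U_0$ and $f$ is flux-free, then $[f]\le C[f^\perp]$.*

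*Proof.* We have $(Pf,Pf)=\rho(\varrho^2+|b|^2/T+\frac32\vartheta^2)$. Hence the form (3.6) has the eigenvalues $u_3,u_3,u_3,u_3\pm\sqrt{5T/3}$, as in [9]. They are nonzero by (A1), so $D\mathcal F$ is invertible. If $f$ is flux-free, then $(v_3Pf,g)=-(v_3f^\perp,g)$ for all $g\in\mathcal N_U$, which gives the inequality. ∎

### 3.2. Estimates along characteristics

Below, $I$ always denotes a subinterval of $(0,1)$ of length $\epsilon$.

**Lemma 3.2.** *There is a compact set $V\subset\mathbb R^3$ with the following property. If $\theta\in[0,1]$, $R\in\mathcal Y_k$ and $\epsilon v\cdot\nabla R+(\nu-\theta K)R=S$, then*
$$\|R\|_{2,k}\le C_0\big(\epsilon^{1/2}|R|_k+\|S\|'_{2,k}+\|R\|_{L^2((0,1)\times V;H^k)}\big), \tag{3.7}$$
$$\|R\|_{\infty,k}\le C_0\big(|R|_k+\|S\|'_{\infty,k}+\sup_I\epsilon^{-1/2}\|R\|_{L^2(I\times V;H^k)}\big). \tag{3.8}$$
*Estimate (3.8) also holds on a half-line, with $\epsilon=1$, for solutions with finite norm.*

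*Proof.* Let $r(x_3,v)=\|R(\cdot,x_3,v)\|_{H^k}$ and $\lambda=\nu/(\epsilon|v_3|)\ge c_0/\epsilon$. Translations in $x'$ preserve the norm of $H^k$. For $v_3>0$ this gives

$$r(x_3,v)\le e^{-\lambda x_3}\mu|R|_k+\int_0^{x_3}\lambda e^{-\lambda(x_3-y)}\nu^{-1}\big(K^+r+\|S\|_{H^k}\big)(y,v)\,dy, \tag{3.9}$$

and the case $v_3<0$ is symmetric. Taking the $L^2$ norm in $x_3$ and using (3.5) with $\gamma$ small, we obtain (3.7).

Put $X=\|R\|_{\infty,k}$ and $A=|R|_k+\|S\|'_{\infty,k}$. For a fixed small $\gamma$, (3.9) and (3.5) give $X\le C_0A+C_0\sup_{x_3}\int_{V_\gamma}r\,dv$. On $V_\gamma$ we have $\lambda\le C_0/\epsilon$. We insert (3.9) once more and apply (3.5) with a second parameter $\gamma'$:

$$X\le C_0A+C_0\gamma'X+C_{\gamma'}\sup_{x_3}\frac1\epsilon\int_0^1e^{-c_0|x_3-y|/\epsilon}\int_{V_{\gamma'}}r(y,v)\,dv\,dy .$$

Choosing $\gamma'$ small proves (3.8). On a half-line the proof is the same, and the characteristics coming from infinity carry no boundary term. ∎

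**Lemma 3.3.** *Let $|U(x)-U_0|\le1/10$, $R\in\mathcal Y_0$ and $\epsilon v\cdot\nabla R+L_UR=S$. For $x_3\le1/2$,*
$$[R](x_3)\le C_0\Big(|R|_0+[R^\perp](x_3)+\frac1\epsilon\int_0^{x_3}\big([R^\perp]+[S]'\big)\,dy\Big).$$
*The symmetric estimate holds for $x_3\ge1/2$.*

*Proof.* Let $V'=\{|v|\le2,\ v_3\ge1\}$. For $v\in V'$ we integrate the equation from $x_3=0$, using $[L_UR]'\le C_0[R^\perp]$. This bounds $\|R(x_3)\|_{L^2(\mathbb T^2\times V')}$ by the right-hand side. The space $\mathcal N_U$ is finite-dimensional, and its elements are determined by their restrictions to $V'$. Hence $[PR]\le C_0\|R\|_{L^2(\mathbb T^2\times V')}+C_0[R^\perp]$. ∎

Let $\mathcal Z_k$ be the space of pairs $(S,h)$ with norm $\|S\|'_{\infty,k}+|h|_k$.

**Lemma 3.4.** *The map $R\mapsto(\epsilon v\cdot\nabla R+L_0R,\ R|_\Sigma)$ is an isomorphism from $\mathcal Y_k$ onto $\mathcal Z_k$.*

*Proof.* With $\nu$ in place of $L_0$, this follows by integration along characteristics. By the method of continuity, it suffices to prove an a priori bound for $\nu-\theta K=(1-\theta)\nu+\theta L_0$ that is uniform in $\theta\in[0,1]$. Tangential derivatives commute with the equation, so we may take $k=0$.

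Let $A$ be the norm of the data and $X=\|R\|_{\infty,0}$. Multiplying the equation by $R/M_0$ gives
$$\int_0^1\big([R^\perp]^2+(1-\theta)[R]^2\big)\,dx_3\le C(A^2+AX).$$
Lemma 3.3, with source $S-(1-\theta)KR$, gives $\int_0^1[R]^2\le C_\epsilon(A^2+AX)$. Then (3.8) gives $X\le C_\epsilon A$. ∎

### 3.3. An elliptic estimate

**Lemma 3.5.** *Let $a=(a_{ij})$ be a symmetric Lipschitz matrix field on $\Omega$ with $\lambda\le a\le\lambda^{-1}$ and $|\nabla a_{ij}|\le\lambda/6$. Let $\zeta\in L^\infty(\Omega)$ be supported in $\mathbb T^2\times\bar I$, and let $\varphi\in H_0^1(\Omega)$ solve $\operatorname{div}(a\nabla\varphi)=\zeta$. Then*
$$\|\nabla^2\varphi\|_{L^2}+\epsilon^{-1/2}\big(\|\nabla\varphi\|_{L^2}+\|\nabla\varphi\|_{L^2(\partial\Omega)}\big)\le C_\lambda\|\zeta\|_{L^2}.$$

*Proof.* The bound for $\nabla^2\varphi$ is standard. The bound for $\nabla\varphi$ follows from the energy identity and $\|\varphi\|_{L^2(\mathbb T^2\times I)}\le\epsilon^{1/2}\|\partial_3\varphi\|_{L^2}$.

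For the trace, let $\Phi_1(x_3)$ and $\Phi_2(x)$ vanish on $\partial\Omega$ and solve
$$-\Phi_1''=\mathbf 1_I+\epsilon,\qquad -\operatorname{div}(a\nabla\Phi_2)=\zeta^2 .$$
The functions $\varphi,\Phi_1,\Phi_2$ belong to $C^1(\bar\Omega)$. We have $|\Phi_1'|\le2\epsilon$, and hence $-\operatorname{div}(a\nabla\Phi_1)\ge\lambda\mathbf 1_I$.

For every $t>0$ we have $2|\zeta|\le t\mathbf 1_I+\zeta^2/t$. The maximum principle gives $2|\varphi|\le t\Phi_1/\lambda+\Phi_2/t$. We take normal derivatives on $\partial\Omega$ and optimize in $t$ at each point, obtaining
$$|\nabla\varphi|^2\le2\epsilon\lambda^{-1}|\partial_3\Phi_2|\quad\text{on }\partial\Omega .$$
Since $\Phi_2\ge0$, the divergence theorem gives $\int_{\partial\Omega}a_{33}|\partial_3\Phi_2|=\int_\Omega\zeta^2$. ∎

## 4. The linearized operator

### 4.1. The uniform estimate

**Proposition 4.1.** *There are $\kappa_0(\sigma)>0$ and $\delta>0$ with the following property. Let $\|U-U_0\|_{W^{1,\infty}}\le\delta$, and let $G_0$ be any function satisfying (2.1) with $\kappa\le\kappa_0$. Suppose that $R\in\mathcal Y_0$ solves*
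$$\epsilon v\cdot\nabla R+L_UR-2Q(G_0,R)=S_1+\epsilon S_2 \tag{4.1}$$
*with $S_1$ microscopic. Then*
$$\|R\|_{\infty,0}+\epsilon^{-1/2}\|[R^\perp]\|_{L^2(0,1)}\le C\big(|R|_0+\mathcal S(S_1,S_2)\big).$$

*Proof.* Put $A=|R|_0+\mathcal S(S_1,S_2)$, $X=\|R\|_{\infty,0}$ and

$$D^2=\frac1\epsilon\int_0^1[R^\perp]^2dx_3,\qquad W^2=\frac1\epsilon\int_0^1e^{-\sigma d/\epsilon}[R]^2dx_3,\qquad B^2=\int_{\partial\Omega}\int|v_3|\frac{R^2}{M_U}\,dv\,dx' .$$

**Step 1: the layers.** We apply Lemma 3.3 with $S=2Q(G_0,R)+S_1+\epsilon S_2$. By (2.1), (3.1), (3.2) and the Cauchy–Schwarz inequality,
$$[R]\le C_0\big([R^\perp]+(1+d/\epsilon)^{1/2}(D+A)+\kappa W\big).$$
We square this and integrate against $\epsilon^{-1}e^{-\sigma d/\epsilon}$. The result is $W\le C_0(D+A+\kappa W)$. For $\kappa_0$ small,

$$W\le C_0(D+A). \tag{4.2}$$

**Step 2: the entropy flux.** Let $J(x_3)=(v_3R,R)$. Multiplying (4.1) by $R/(\epsilon M_U)$ gives

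$$\frac12J'+\frac1\epsilon(L_UR,R)=\frac1\epsilon\big(2Q(G_0,R)+S_1,\,R^\perp\big)+(S_2,R)+\frac12\iint R^2\,v\cdot\nabla M_U^{-1}\,dv\,dx' . \tag{4.3}$$

We have $|v\cdot\nabla M_U^{-1}|\le C_0\delta\langle v\rangle^3M_U^{-1}$. Hence the $L^1(0,1)$ norm of the right-hand side is at most
$$C_0(\kappa WD+AD+AX+\delta X^2).$$
Moreover $J(1)-J(0)\ge B^2-C_0A^2$.

We integrate (4.3) over $(0,1)$ and use (3.2) and (4.2). For $\kappa_0$ small this bounds $D$ and $B$. Integrating (4.3) over $(0,x_3)$ then bounds $J$. We obtain

$$D^2+B^2+\sup|J|\le C_0E^2,\qquad E^2:=\delta X^2+AX+A^2. \tag{4.4}$$

**Step 3: the pressure.** Let $b$ and $\varpi$ be the coefficients of $PR$. Consider the collision invariants
$$\psi_0=\frac{|v-u|^2}{3\rho T},\qquad \psi_i=\frac{v_i-u_i}\rho\quad(i=1,2,3).$$
They satisfy $\int\psi_0R\,dv=\varpi$ and $\int\psi_iR\,dv=b_i$. Taking the corresponding moments of (4.1), we find

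$$\partial_j\big(u_j\varpi+\tfrac53b_j+r_{0j}\big)=g_0,\qquad \partial_j\big(u_jb_i+T\varpi\,\delta_{ij}+r_{ij}\big)=g_i . \tag{4.5}$$

Here, for $l=0,\dots,3$,
$$r_{lj}=\int v_j\psi_lR^\perp dv,\qquad g_l=\int\big(R\,v\cdot\nabla\psi_l+\psi_lS_2\big)\,dv .$$
Thus $\|r\|_{L^2}\le C\epsilon^{1/2}D$ and $\|g\|_{L^2}\le C(\delta X+A)$. The normal traces of the fluxes in (4.5) are $\int v_3\psi_lR\,dv$, and their $L^2(\partial\Omega)$ norms are at most $CB$.

Put $a_{ij}=T\delta_{ij}-\frac35u_iu_j$. This matrix is uniformly positive definite because $U_0$ is subsonic. For $\delta$ small it satisfies the hypotheses of Lemma 3.5. Take $\zeta$ and $\varphi$ as in that lemma.

We test the second equation in (4.5) with $\partial_i\varphi$, test the first with $\frac35u\cdot\nabla\varphi$, and subtract. The terms $u_jb_i\partial_{ij}\varphi$ cancel, and the leading term that remains is $\int\varpi\,a_{ij}\partial_{ij}\varphi$. Every term in which a derivative falls on $U$ is bounded by $C\delta X\|\nabla\varphi\|_{L^2}$. Therefore

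$$\Big|\int_\Omega\varpi\zeta\Big|\le C\Big(\epsilon^{1/2}D\|\nabla^2\varphi\|_{L^2}+(\delta X+A)\|\nabla\varphi\|_{L^2}+B\|\nabla\varphi\|_{L^2(\partial\Omega)}\Big)\le C\epsilon^{1/2}E\|\zeta\|_{L^2}.$$

By duality, for every $I$,

$$\epsilon^{-1}\|\varpi\|^2_{L^2(\mathbb T^2\times I)}\le CE^2. \tag{4.6}$$

**Step 4: conclusion.** Since $u_3\ge c>0$, identity (3.6) and Young's inequality give
$$[R]^2\le C\big(|J|+\|\varpi\|^2_{L^2(\mathbb T^2)}+[R^\perp]^2\big).$$
By (4.4) and (4.6), $\epsilon^{-1}\int_I[R]^2\le CE^2$ for every $I$.

We now write (4.1) as
$$\epsilon v\cdot\nabla R+L_0R=2Q(M_U-M_0+G_0,R)+S_1+\epsilon S_2$$
and apply (3.8). We obtain $X\le(C\delta+C_0\kappa)X+CE$. For $\kappa_0$ and $\delta$ small this gives $X\le CA$. Then (4.4) gives $D\le CA$. ∎

### 4.2. Proof of Claim 1

Write $F=M_U+G_0+G$ and $\bar F=M_{\bar U}+G_0+\bar G$. We split $F-\bar F=R+N$, where

$$R=DM_U(U-\bar U)+G-\bar G,\qquad N=M_U-M_{\bar U}-DM_U(U-\bar U).$$

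The normal flux of $R$ is $D\mathcal F(U)(U-\bar U)$. With $X=\|R\|_{\infty,0}$, Lemma 3.1 therefore gives
$$\|U-\bar U\|_{L^\infty L^2}+\|G-\bar G\|_{\infty,0}\le CX .$$
No derivative of $U-\bar U$ appears in
$$\nabla N=(DM_U-DM_{\bar U})\nabla\bar U-D^2M_U(\nabla U,U-\bar U).$$
Hence $\|N\|_{\infty,0}+\|\nabla N\|_{\infty,0}\le C\delta X$.

Subtracting the two equations, we see that $R$ solves (4.1) with $R=-N$ on $\Sigma$ and with the sources

$$\tilde S_1=2Q(M_U-M_{\bar U},\bar G)+2Q(G_0,N)+Q(G+\bar G,G-\bar G)-S_1,\qquad \tilde S_2=-v\cdot\nabla N-S_2 .$$

Each collision term contains one of $G,\bar G,G_0$, whose norm $\|\cdot\|_{2,2}$ is $O(\epsilon^{1/2})$. By (3.3) and Definition 2.1, $\mathcal S(\tilde S_1,\tilde S_2)\le C\delta X+\mathcal S(S_1,S_2)$. Proposition 4.1 gives the claim once $\delta$ is small. ∎

## 5. The nonlinear problem

### 5.1. Bounds independent of the Knudsen number

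Let $e=Q(F_0,F_0)-\epsilon v\cdot\nabla F_0$. For $x_3\le1/2$ it equals
$$(\chi^2-\chi)Q(H_0^-,H_0^-)-\epsilon\chi'v_3H_0^-,$$
and the formula on the other half is symmetric. Thus $e$ is microscopic, independent of $x'$ and supported in $d\ge1/4$. In particular $|e|\le C\epsilon^2\langle v\rangle\mu$.

For $t\in[0,1]$ we consider the problem

$$\epsilon v\cdot\nabla F=Q(F,F)-(1-t)e,\qquad F|_\Sigma=h_0+t(h-h_0). \tag{5.1}$$

It is solved by $F_0$ at $t=0$, and it is (1.1) at $t=1$.

Let $F\in\mathcal Y_s$ solve (5.1), with $Y=\|F-F_0\|_{\infty,s}$ small. By Lemma 3.1 we can define $U$ and $G$ by

$$\mathcal F(U)=\int v_3\Psi F\,dv,\qquad G=F-M_U-G_0 .$$

Then $G$ is flux-free. The conservation laws read
$$\partial_3\mathcal F(U)=-\operatorname{div}_{x'}\int v'\Psi\,(F-F_0)\,dv,$$
and they contain no negative power of $\epsilon$. Consequently

$$\|U-U_0\|_{L^\infty H^s}+\|\nabla U\|_{L^\infty H^{s-1}}+\|M_U-M_0\|_{\infty,s}+\|G\|_{\infty,s}\le CY. \tag{5.2}$$

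Since $s\ge3$, this implies $\|U-U_0\|_{W^{1,\infty}}\le CY$. We put $Z=\epsilon^{-1/2}\|G\|_{2,s-1}$.

**Proposition 5.1.** *There is $\delta_1>0$ such that $Y+Z\le\delta_1$ implies $Y+Z\le C(\eta+\epsilon)$.*

*Proof.* Subtracting the equation of $F_0$, we get

$$\epsilon v\cdot\nabla(M_U+G)=2Q(M_U,G)+2Q(G_0,M_U-M_0+G)+Q(G,G)+te. \tag{5.3}$$

For a tangential derivative $\partial^\alpha$ with $|\alpha|\le s$, write $\partial^\alpha(F-F_0)=R_\alpha+N_\alpha$, where

$$R_\alpha=DM_U\,\partial^\alpha(U-U_0)+\partial^\alpha G,\qquad N_\alpha=\partial^\alpha(M_U-M_0)-DM_U\,\partial^\alpha(U-U_0).$$

For $\alpha=0$, both $N_0$ and $\nabla N_0=-D^2M_U(\nabla U,U-U_0)$ are quadratic. For $\alpha\ne0$, both $N_\alpha$ and $\nabla N_\alpha$ are sums of terms
$$D^jM_U(\partial^{\beta_1}\nabla U,\dots,\partial^{\beta_j}\nabla U),\qquad j\ge2,\quad \sum|\beta_i|\le s-1 .$$
The product estimates in $H^{s-1}(\mathbb T^2)$ and (5.2) give
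$$\|N_\alpha\|_{\infty,0}+\|\nabla N_\alpha\|_{\infty,0}\le CY^2 .$$

We apply $\partial^\alpha$ to (5.3). Since $L_UR_\alpha=L_U\partial^\alpha G$, the function $R_\alpha$ solves (4.1) with $S_2=-v\cdot\nabla N_\alpha$ and

$$S_1=2\sum_{0\ne\beta\le\alpha}\binom\alpha\beta Q(\partial^\beta M_U,\partial^{\alpha-\beta}G)+\partial^\alpha Q(G,G)+2Q(G_0,N_\alpha)+t\,\partial^\alpha e .$$

Every product in the first two terms has a factor $G$ with at most $s-1$ derivatives. To bound $\|S_1\|'_{2,0}$, we estimate that factor by $\|G\|_{2,s-1}$ and the other one by (5.2). The remaining Sobolev exponents are nonnegative and add up to at least $s-1\ge2$, so (3.3) applies. We also have $\|G_0\|_{2,2}\le C\epsilon^{1/2}$, and $\|S_1\|'_{\infty,0}\le C(Y^2+\epsilon^2)$. Altogether,
$$|R_\alpha|_0+\mathcal S(S_1,S_2)\le C\Theta,\qquad \Theta:=\eta+\epsilon+Y^2+YZ .$$
Proposition 4.1 yields

$$Y+\epsilon^{-1/2}\sum_{|\alpha|\le s}\|[R_\alpha^\perp]\|_{L^2(0,1)}\le C\Theta. \tag{5.4}$$

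The function $\partial^\alpha G$ is flux-free, and $(\partial^\alpha G)^\perp=R_\alpha^\perp$. Lemma 3.1 and (5.4) give $\|G\|_{L^2((0,1)\times V;H^s)}\le C\epsilon^{1/2}\Theta$.

Finally, (5.3) can be written as $\epsilon v\cdot\nabla G+L_0G=S$, with
$$S=2Q(M_U-M_0+G_0,G)+Q(G,G)+2Q(G_0,M_U-M_0)+te-\epsilon v\cdot\nabla M_U .$$
We have $|G|_{s-1}\le CY$ and
$$\epsilon^{-1/2}\|S\|'_{2,s-1}\le(C_0\kappa+CY)Z+C(Y+\epsilon).$$
For $\kappa_0$ small, (3.7) gives $Z\le C(Y+\Theta)$. Together with (5.4), this shows that $Y+Z\le C(\eta+\epsilon)+C(Y+Z)^2$. ∎

### 5.2. Proof of Claim 2

**Invertibility of the linearization.** Fix $\epsilon$, and let $F$ solve (5.1) with $Y+Z\le\delta_1$. For $\tau\in[0,1]$ put
$$F_\tau=M_{U_0+\tau(U-U_0)}+\tau G_0+\tau G,\qquad \mathcal A_\tau R=\big(\epsilon v\cdot\nabla R-2Q(F_\tau,R),\ R|_\Sigma\big).$$

Suppose that $\mathcal A_\tau R=(S,g)$. We apply Proposition 4.1 with the layer $\tau G_0$ and the sources $S_1=2\tau Q(G,R)$, $S_2=S/\epsilon$. The contribution of $S_1$ is at most $C(Y+Z)\|R\|_{\infty,0}$, and it is absorbed if $\delta_1$ is small. Thus $\|R\|_{\infty,0}\le C_\epsilon\|(S,g)\|_{\mathcal Z_0}$.

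By (3.3), the commutator of $\partial^\alpha$ with $Q(F_\tau,\cdot)$, applied to $R$, is bounded in $\|\cdot\|'_{\infty,0}$ by $C\|R\|_{\infty,|\alpha|-1}$. Induction on $|\alpha|$ gives
$$\|R\|_{\mathcal Y_s}\le C_\epsilon\|\mathcal A_\tau R\|_{\mathcal Z_s},$$
uniformly in $\tau$. The operator $\mathcal A_0$ is invertible by Lemma 3.4. By the method of continuity, so is $\mathcal A_1$, which is the linearization of (5.1) at $F$.

**Continuation.** Problem (5.1) defines a quadratic map from $\mathcal Y_s$ to $\mathcal Z_s$. For fixed $\epsilon$, the quantity $Y+Z$ is a Lipschitz function of $F$. By the implicit function theorem, a solution with $Y+Z\le\delta_1/2$ extends over a $t$-interval of length at least $1/C_\epsilon$, on which $Y+Z\le\delta_1$.

Proposition 5.1 improves this bound to $C(\eta+\epsilon)$, which is at most $\delta_1/2$ if $\eta_0$ and $\epsilon_0$ are small. Starting from $F_0$, we reach $t=1$ in finitely many steps. Estimate (2.2) follows from (5.2).

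**Positivity.** We have $|F-M_0|\le\lambda\mu$ with $\lambda=\kappa+C(\eta+\epsilon)$. Hence $\nu[F]\ge\nu/2$. Moreover, the negative part $F_-$ vanishes for $|v|\le n(\lambda)$, where $n(\lambda)\to\infty$ as $\lambda\to0$.

Let $A=\operatorname{ess\,sup}F_-/\mu$. By (3.4),
$$Q^+(F,F)\ge-2Q^+(F_+,F_-)\ge-2A\,Q^+(M_0+\lambda\mu,\mu)\ge-C_0A\big(\langle v\rangle^{-1}+\lambda\langle v\rangle\big)\mu .$$
We integrate $\epsilon v\cdot\nabla F+\nu[F]F=Q^+(F,F)$ along characteristics and use $h\ge0$. This gives $A\le C_0(n(\lambda)^{-2}+\lambda)A$. So $A=0$ if $\kappa_0,\eta_0,\epsilon_0$ are small. ∎

### 5.3. Proof of Claim 3

**The bulk.** By (5.2), along a sequence $\epsilon\to0$ the functions $U^\epsilon$ converge uniformly to some $U$ with the stated bounds. We have $\|G_0+G^\epsilon\|_{2,0}\le C\epsilon^{1/2}$. Hence the conservation laws $\operatorname{div}\int v\Psi F^\epsilon dv=0$ pass to the limit and give (1.2).

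**The layers.** We treat the wall $x_3=0$, the other one being symmetric. The function $f^\epsilon(x',y,v)=F^\epsilon(x',\epsilon y,v)$ solves
$$v_3\partial_yf^\epsilon=Q(f^\epsilon,f^\epsilon)-\epsilon v'\cdot\nabla_{x'}f^\epsilon,\qquad |f^\epsilon|+|\nabla_{x'}f^\epsilon|\le C\mu .$$
Let $\phi(v)$ be bounded, with compact support in $\{v_3\ne0\}$. Then the averages $\int f^\epsilon\phi\,dv$ are Lipschitz in $(x',y)$, uniformly in $\epsilon$. Along a subsequence, $f^\epsilon/\mu$ therefore converges weakly-$*$ in $L^\infty(\mathbb R^3_v)$ at every point $(x',y)$ with $y\ge0$. Call the limit $f/\mu$.

The products $f^\epsilon(v)f^\epsilon(v_*)$ converge in the same sense on $\mathbb R^6$. Hence $\int Q(f^\epsilon,f^\epsilon)\phi\,dv$ converges to $\int Q(f,f)\phi\,dv$. It follows that $H^-=f-M_{U^-}$ satisfies the first two lines of (1.3).

The difference $H^--H_0^-$ is the weak limit of $G^\epsilon(x',\epsilon y,v)$. So it is flux-free, and (2.2) gives
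$$\|H^--H_0^-\|_{\infty,s}+\|H^--H_0^-\|_{2,s-1}\le C\eta .$$

**Exponential decay.** Fix $x'$, write $H=H^-(x',\cdot)$, and use the scalar product associated with $M_{U^-(x')}$. By Sobolev embedding,
$$\int_0^\infty[H]^2dy\le C,\qquad |H|\le(C\eta+\kappa e^{-\sigma y})\mu .$$
Put $j=(v_3H,H)$. By (3.2) and Lemma 3.1,
$$\tfrac12j'\le-c[H]^2+C[H]^3\le-\tfrac c2[H]^2\qquad\text{for }y\ge y_0,$$
provided that $y_0$ is large and $\eta_0$ is small.

Since $|j|\le[H]^2$, the function $j$ is integrable. It is nonincreasing for $y\ge y_0$, so it is nonnegative there and satisfies $j'\le-cj$. Consequently $\int_y^\infty[H]^2\le Ce^{-cy}$.

Now let $w=\min(e^{\sigma'y},n)$, with $\sigma'>0$ small. Then
$$v_3\partial_y(wH)+L_0(wH)=2Q(M_{U^-}-M_0,wH)+Q(H,wH)+v_3w'H .$$
The norm of the right-hand side is at most $(C\eta+C_0\kappa+\sigma')\sup|wH|/\mu$, so it can be absorbed in the half-line version of (3.8). This gives $|wH|\le C\mu$, uniformly in $n$ and $x'$. Letting $n\to\infty$ proves Claim 3, and completes the proof of Theorem 2.2. ∎

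## 6. Application to walls at rest

We need reference layers with Maxwellian data whose decay rate does not degenerate as the drift tends to zero. Layers with uniform decay are studied in [5, 21]. We construct the form that we need, following the linear theory of [3].

In this section all functions are independent of $x'$ and invariant under rotations of $v'$. Let $M_*=M_{(1,0,1)}$ and $L=-2Q(M_*,\cdot)$, and use the scalar product associated with $M_*$. We put
$$\mathcal N'=\operatorname{span}\{M_*,|v|^2M_*\},\qquad \|g\|_\sigma=\|e^{\sigma y}g\|_{\infty,0}+\|e^{\sigma y}g\|_{2,0}.$$

**Lemma 6.1.** *There is an absolute constant $\sigma>0$ with the following property. Let $S$ be microscopic, and let $A=|h|_0+\|S/\langle v\rangle\|_\sigma$ be finite. Then there is a unique pair $(q,g)$, with $q\in\mathcal N'$ and $\|g\|_\sigma<\infty$, such that*
$$v_3\partial_yg+Lg=S,\qquad g(0,v)=h-q\quad\text{for }v_3>0 .$$
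*Moreover $|q|_0+\|g\|_\sigma\le C_0A$.*

*Proof.* Let $\ell\ge1$. We extend $S$ from $(0,\ell)$ to $(0,2\ell)$, and $h$ to the second wall, by the reflection $(y,v_3)\mapsto(2\ell-y,-v_3)$. Lemma 3.4, after rescaling, gives a unique solution of $v_3\partial_yf+Lf=S$ with these data.

By uniqueness, $f(\ell,\cdot)$ is even in $v_3$. The normal fluxes of $f$ are independent of $y$, and those of mass and energy vanish at $y=\ell$. So they vanish everywhere.

Let $\xi=(|v|^2-5)M_*$. The function $v_3\xi$ is microscopic. By (3.2) there is $\beta=\beta^\perp$ with $L\beta=v_3\xi$ and $[\beta]<\infty$. Put $\Lambda(f)=(v_3\beta,f)$. Then
$$\Lambda(\xi)=(L\beta,\beta)>0,\qquad \int v_3^2\,\xi\,dv=0,\qquad \int v_3^2M_*\,dv=1 .$$
We can therefore choose $q\in\mathcal N'$ such that $g=f-q$ is flux-free and $\Lambda(g)=0$ at $y=\ell$.

The mass flux, the normal momentum flux and $\Lambda$ determine a rotation-invariant element of $\ker L$. Hence $[g]\le C_0([g^\perp]+|\Lambda(g)|)$. Also
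$$\partial_y\Lambda(g)=(S,\beta)-(v_3\xi,g)=(S,\beta).$$
Integrating from $\ell$, we get $\|e^{\sigma y}\Lambda(g)\|_{L^2(0,\ell)}\le C_0A/\sigma$.

We multiply the equation of $g$ by $e^{2\sigma y}g/M_*$ and integrate over $(0,\ell)$. The boundary term at $y=\ell$ vanishes by symmetry. At $y=0$ we have $(v_3g,g)=(v_3f,f)\le C_0A^2$, because $(v_3q,q)=(v_3q,g)=0$. Thus
$$\int_0^\ell e^{2\sigma y}[g^\perp]^2dy\le C_0A^2+C_0\sigma\int_0^\ell e^{2\sigma y}[g]^2dy .$$
Fixing $\sigma$ small, we conclude that $\int_0^\ell e^{2\sigma y}[g]^2\le C_0A^2$.

Lemma 3.3 bounds $\int_0^1[f]^2dy$, and hence $|q|_0\le C_0A$. Next we apply Lemma 3.2 to $wg$, where $w=e^{\sigma\min(y,2\ell-y)}$. The extra source $v_3w'g$ is absorbed for $\sigma$ small. This bounds both norms of $wg$ by $C_0A$, uniformly in $\ell$. A weak limit as $\ell\to\infty$ gives the solution.

If $h=0$ and $S=0$, then $g$ is flux-free, and $f=g+q$ satisfies $(v_3f,f)=(v_3g,g)\to0$. The energy identity gives $f^\perp=0$, so $f$ is constant in $y$ and equal to $q$. Since $f(0,v)=0$ for $v_3>0$, we get $q=0$ and $g=0$. ∎

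*Proof of Theorem 1.3.* Let $U_0=(1,me_3,1)$ with $|m|$ small. For $z=(\rho-1,T-1)$ write
$$M_{(\rho,0,T)}=M_*+\mathsf l(z)+\mathsf n(z),$$
where $\mathsf l:\mathbb R^2\to\mathcal N'$ is a linear isomorphism and $\mathsf n$ vanishes to second order at $z=0$.

Given $(z,g)$, let $(q,\tilde g)$ be the solution in Lemma 6.1 for
$$h=M_*-M_0+\mathsf n(z),\qquad S=2Q(M_0-M_*,g)+Q(g,g).$$
By (3.3), the map $(z,g)\mapsto(-\mathsf l^{-1}q,\tilde g)$ is a contraction on a ball $|z|+\|g\|_\sigma\le C_0|m|$ when $|m|$ is small. Its fixed point satisfies
$$v_3\partial_yg=2Q(M_0,g)+Q(g,g),\qquad M_0+g(0,\cdot)=M_{(\rho,0,T)}\quad\text{for }v_3>0 .$$

For $m>0$ this gives $H_0^-$ and $(\rho_m^-,T_m^-)$. Applying the construction to $-m$ and reflecting $v_3$ gives $H_0^+$ and $(\rho_m^+,T_m^+)$.

Thus (A2) holds with an absolute constant $\sigma$ and with $\kappa\le C_0m$. The threshold $\kappa_0(\sigma)$ does not depend on $m$, so Theorem 2.2 applies for all small $m>0$. The wall data in the statement are positive and satisfy $|h-h_0|_3\le C\eta_m$, and it remains to choose $\eta_m$ small. ∎
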